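\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,xcolor}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sdim}{sdim}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
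\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mul}{\mathsf{m}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\notations}[1]{\begin{center}\fcolorbox{black}{black!10}{%
\begin{minipage}{0.85\textwidth}\textbf{Notations.} \emph{#1}\end{minipage}}\end{center}}

\title[Asymptotic categories for $G(d,1,n)$]{Curved modules over quantum Borel algebras and asymptotic categories for the complex reflection groups $G(d,1,n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

The purpose of this article is to construct, for the complex reflection group $G(d,1,n)$, an analogue of the asymptotic category of a Weyl group. For a Weyl group, Lusztig defined a ring which becomes isomorphic to the Hecke algebra after an extension of scalars. This ring has one factor for each family of unipotent characters, and each factor is the Grothendieck ring of a multifusion category \cite{Lu97}. The Drinfeld center of this category has one simple object for each member of the family, and its $S$-matrix is the Fourier matrix \cite{BFO,Lu15}. A single category thus links the Hecke algebra to the Fourier transform. For $G(d,1,n)$, we have the Hecke algebra of Ariki and Koike \cite{AK} and the unipotent characters and Fourier matrices of Malle \cite{Ma}, but no reductive group from which to obtain such a category.

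Braided categories with Malle's $S$-matrices were constructed by Bonnaf\'e and Rouquier for cyclic groups \cite{BR}, and by Lacabanne for some and then for all families of $G(d,1,n)$ \cite{La1,La2}. They play the role of the Drinfeld center, but they are not obtained as centers of categories attached to the Hecke algebra. In the cyclic case, Bonnaf\'e and Rouquier asked how their category compares with the center of the stable category of the Taft algebra. For one family of $G(d,d,n)$, an asymptotic category was proposed by Lacabanne, Tubbenhauer and Vaz \cite{LTV}, and it is a fusion category. This cannot be expected in general: already for cyclic groups, there is an obstruction in the Witt group, see Remark \ref{rk:witt}.

We therefore use \emph{derived multifusion categories}, by which we mean smooth, proper and rigid monoidal $\ZZ/2\ZZ$-graded dg categories. We write $\Gr$ for the numerical Grothendieck ring. Let $\cH$ be the spetsial Hecke algebra of $W=G(d,1,n)$ over the Rouquier ring $\cO=\ZZ[q^{\pm1},(q^k-1)^{-1}\ (k\geq1)]$. For $\chi\in\Irr(W)$, let $f_\chi$ be the coefficient of the highest power of $q$ in its Schur element. We prove the following.

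\begin{thmintro}\label{thm:main}
Let $d\geq2$ and $n\geq1$. To every family $\cF$ of unipotent characters of $W$, with Fourier matrix $\mathbb{S}$ and special character $\mathrm{sp}$, one can attach a derived multifusion category $\cJ_\cF$ in such a way that:
\begin{enumerate}
\item There is an isomorphism of $\cO$-algebras
\[
\cH\simeq\prod_\cF\cO\otimes_\ZZ\Gr(\cJ_\cF).
\]
The irreducible characters of $\Gr(\cJ_\cF)$ correspond to the $\chi\in\Irr(W)\cap\cF$, and $\sum_\chi f_\chi^{-1}\chi$ is a symmetrizing form on $\Gr(\cJ_\cF)$ over $\ZZ$.
\item The Drinfeld center of $\cJ_\cF$ is semisimple, and its simple objects up to shift form a family $(Z_x)_{x\in\cF}$. It has a pivotal structure for which the $S$-matrix is $\mathbb{S}/\mathbb{S}_{\mathrm{sp},\mathrm{sp}}$ and the twist of $Z_x$ is the eigenvalue of the Frobenius on $x$.
\item The class of $Z_x$ in $\Gr(\cJ_\cF)$ acts in the representation $\chi$ by the scalar $\mathbb{S}_{x,\chi}/\mathbb{S}_{\mathrm{sp},\chi}$.
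\end{enumerate}
\end{thmintro}

The construction starts from the negative part of the quantum group of a Levi subalgebra of $\mathfrak{gl}_N$ at a $2d$-th root of unity. The element $\sum_iF_i^d$ is central and primitive, so its matrix factorizations form a monoidal category $\cA_I$. We show that the center of $\cA_I$ is semisimple, and that its simple objects come from the tilting modules for the Drinfeld double studied in \cite{La1}. The categories $\cA_I$ for various Levi subalgebras are then tensored together along the standard tableaux of the family, and $\cJ_\cF$ is a category of endofunctors of the result. We do not obtain a canonical basis of $\Gr(\cJ_\cF)$, and we do not treat the other spetsial groups.

Several ideas are borrowed. In rank one, $\cA_I$ is a stable category as in \cite{Kh,BR}, and hypersurfaces in quantum Borel algebras appear in \cite{NP}. The exceptional collection of Lemma \ref{lem:exc} is modeled on Beilinson's \cite{Be}. Our bimodules imitate, one categorical level higher, singular Soergel bimodules \cite{Wi} and ladder webs \cite{CKM}, colored by roots of unity as in \cite{RW}. The formulas for the generators of $\cH$ follow the pattern of Brundan--Kleshchev and Rouquier \cite{BK,Ro}.

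The first Section collects general results on centers and traces of dg categories. In the second Section, we define the categories $\cA_I$ and compute their centers. The third Section contains the definition of $\cJ_\cF$ and the comparison of its center with Malle's $\mathbb{Z}$-modular datum. In the last Section, we identify its Grothendieck ring.

\section{Rigid dg categories and their centers}

\subsection{Notations}

Let $\KK=\CC[\beta^{\pm1}]$ with $\beta$ of degree $2$, so that dg $\KK$-modules are $\ZZ/2\ZZ$-graded complexes. We write $\sdim$ for their Euler characteristic. A \emph{category} is a compactly generated $\KK$-linear stable $\infty$-category, functors preserve colimits, and categories are tensored over $\KK$. A fusion category is regarded as such a category by taking $\ZZ/2\ZZ$-graded complexes. Coends are derived and run over compact objects. Equalities of morphisms are meant in the homotopy category.

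A category is \emph{semisimple} if it is a finite product of copies of the category of $\KK$-modules. It is \emph{proper} if the $\Hom$ complexes between compact objects have finite dimensional cohomology, and \emph{smooth} if its identity is a compact object of the category of endofunctors. A functor is \emph{finite} if it preserves compact objects. If $\cM$ and $\cN$ are smooth and proper, the compact objects of $\Fun(\cM,\cN)$ are the finite functors, and these have finite left and right adjoints \cite{TV}. We denote the right adjoint of $F$ by $F^R$. The group $\Gr(\cM)$ is the quotient of the Grothendieck group $K_0(\cM)$ of compact objects by the common kernel of the forms $\sdim\Hom(G,-)$, for $G$ compact.

A monoidal category $\cA$ is \emph{rigid} if its unit is compact and its compact objects have duals on both sides. We denote its tensor product by $\mul\colon\cA\otimes\cA\to\cA$, and by $\cA^\rev$ the same category with reversed product. We use the following properties of rigid categories \cite[Chapter 1, Section 9]{GR}. Adjoints of module functors are module functors. The canonical functor $p\colon\cM\otimes\cN\to\cM\otimes_\cA\cN$ is finite and $p^R$ is induced by $\mul^R$. We have $\Fun_\cA(\cM,\cN)\simeq\cM^\vee\otimes_\cA\cN$, and the forgetful functor is $p^R$. Finally, $\mul^R(\one)=\int^YY^*\boxtimes Y$ corresponds to the identity functor of $\cA$, so it is compact if $\cA$ is smooth.

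\subsection{Centers and traces}

The center $\cZ(\cA)$ is the braided category of bimodule endofunctors of $\cA$. If $\cA$ is rigid, the forgetful functor $\cZ(\cA)\to\cA$ is conservative and has a left adjoint $L$. The object underlying $LX$ is $\int^YY^*\otimes X\otimes Y$, and $L(z\otimes X)\simeq z\otimes LX$ for dualizable $z\in\cZ(\cA)$. As a bimodule functor, $L\one=\mul\circ\mul^R$.

For rigid pivotal categories, the center coincides with the categorical trace, and is therefore functorial \cite{BZN}, \cite[Section 3]{GKRV}. More precisely, an $(\cA,\cA')$-bimodule category $\cM$ defines a functor $\Tr(\cM)\colon\cZ(\cA)\to\cZ(\cA')$ with
\begin{equation}\label{eq:trace}
\Hom(LX',\Tr(\cM)LX)=\int^{Y\in\cM}\Hom(Y\otimes X',X\otimes Y)
\end{equation}
for compact $X$ and $X'$, and the following holds.
\begin{enumerate}
\item[(T1)] Relative tensor products of bimodules go to composites. A finite bimodule functor $F$ induces a natural transformation $\Tr(F)$, compatibly with horizontal and vertical composition. Its action on the twisted Hochschild homology \eqref{eq:trace} is given by $Y\mapsto F(Y)$, and is additive in exact triangles \cite{HSS}.
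\item[(T2)] If $\iota\colon\cA\to\cA'$ is monoidal, then $\cA'$ is a bimodule in two ways. The first gives a functor $\iota_*$ with $\iota_*L=L\iota$, and the second its right adjoint $\iota^*$. The unit and counit are the traces of $\iota$ and of $\mul\colon\cA'\otimes_\cA\cA'\to\cA'$.
\item[(T3)] The algebra $\End(L\one)$ is the Hochschild homology of $\cA$. For dualizable $z\in\cZ(\cA)$, the endomorphism $\omega_z=\Tr(z)$ of the identity of $\cZ(\cA)$ is the left partial trace over $z$ of the double braiding. On $LX$ it is the class of the half-braiding $z\otimes X\to X\otimes z$. In particular, on $L\one$ it is the image of the class of $z$ in $K_0(\cA)$.
\end{enumerate}

\subsection{Separable categories}

\begin{definition}
A \emph{derived multifusion category} is a smooth and proper rigid category. We call it \emph{separable} if its center is semisimple with simple unit.
\end{definition}

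\begin{lemma}\label{lem:finite}
Let $\cA$ be separable, and let $\cM$ and $\cN$ be smooth and proper right and left modules. Then $\cM\otimes_\cA\cN$ is smooth and proper, and an object $X$ of it is compact if and only if $p^RX$ is compact.
\end{lemma}

\begin{proof}
The counit $L\one\to\one$ is non-zero, so it splits. Hence the identity of $\cM\otimes_\cA\cN$ is a retract of $p\circ p^R$. The functor $p^R$ is finite because $\mul^R(\one)$ is compact. As $\cM\otimes\cN$ is smooth and proper, the three assertions follow.
\end{proof}

\begin{proposition}\label{prop:morita}
Let $\cA$ be separable and let $\cM\neq0$ be a smooth and proper right module. Then $\cJ=\End_\cA(\cM)$ is a derived multifusion category whose compact objects are the finite module functors. The action of $\cZ(\cA)$ on $\cM$ gives a braided equivalence $\cZ(\cA)\simeq\cZ(\cJ)$.
\end{proposition}

\begin{proof}
The first assertion follows from Lemma \ref{lem:finite}, duals being given by adjoint functors. It also applies to $\cE=\End_\cA(\cA\oplus\cM)$. Write the unit of $\cE$ as $e_1\oplus e_2$, so that $e_1\cE e_1=\cA$ and $e_2\cE e_2=\cJ$. The center is a Morita invariant, so it suffices to show that the multiplication $\cE e\otimes_{e\cE e}e\cE\to\cE$ is an equivalence for $e=e_1$ and $e=e_2$. It is fully faithful, since by duality and the Yoneda lemma
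\[
\Hom(X\boxtimes Y,X'\boxtimes Y')=\int^{A\in e\cE e}\Hom(X,X'A^*)\otimes\Hom(Y,AY')=\Hom(XY,X'Y').
\]
Its image is the ideal generated by $e$. For $e_1$, this ideal is $\cE$ because $\cJ=\cM\otimes_\cA\cM^\vee$. For $e_2$, it contains a non-zero compact object $X$ of $\cA$, namely $F^RF$ for a non-zero finite $F\colon\cA\to\cM$. There is a non-zero morphism $L(X^*\otimes X)\to\one$ in $\cZ(\cA)$, and it splits. The ideal therefore contains $e_1$.
\end{proof}

\subsection{Tensor product over a pointed category}

Let $\cP$ be a pointed braided fusion category, and let $\cA$ and $\cA'$ be derived multifusion categories with braided functors from $\cP$ to their centers. They are algebras in $\cP$-module categories, and we can form the monoidal category $\cC=\cA\otimes_\cP\cA'^{\rev}$. Its right modules are the $(\cA',\cA)$-bimodules in $\cP$-module categories. Following \cite{BJSS}, we call these bimodules and their functors \emph{centered}. A centered endofunctor of the bimodule $\cA$ commutes with the isomorphism between the left and right actions of $\cP$. As an object of $\cZ(\cA)$, it therefore centralizes $\cP$.

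\begin{proposition}\label{prop:relative}
The category $\cC$ is derived multifusion, and centered functors form a full subcategory of bimodule functors.

Suppose that $\cZ(\cA')=\cP$ and that $\cZ(\cA)$ is semisimple. Then there is a fully faithful functor $r\colon\cZ(\cC)\to\cZ(\cA)$, braided on homotopy categories, whose image centralizes $\cP$. If $\cP\to\cZ(\cA)$ extends to a braided functor $\cE\boxtimes\cP\to\cZ(\cA)$, the image of $r$ contains that of $\cE$.
\end{proposition}

\begin{proof}
Let $\cB=\cA\otimes\cA'^{\rev}$. The monoidal functor $p\colon\cB\to\cC$ is finite and its image generates, so $\cC$ is rigid. It is smooth and proper by Lemma \ref{lem:finite}.

As a left $\cB$-module, $\cC$ is the category of right modules over the separable algebra $R=\bigoplus_{X\in\Irr(\cP)}X^*\boxtimes X$. So $\cC\otimes_\cB\cC$ is the category of $p(R)$-modules in $\cC$, and $\mul\colon\cC\otimes_\cB\cC\to\cC$ is $-\otimes_{p(R)}\one$. The composite
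\[
\one\longrightarrow\one\otimes_{p(R)}\one=\mul\mul^R(\one)\longrightarrow\one
\]
is the identity, and the first map is a split epimorphism by separability. Hence the counit of $\mul\mul^R$ is invertible at $\one$, and then everywhere since it is a map of module functors. Precomposition with $\mul$, or with a base change of $\mul$, is therefore fully faithful. This proves the assertion on centered functors, and gives a fully faithful functor
\[
r\colon\cZ(\cC)\longrightarrow\Fun_{\cB\text{-}\cB}(\cB,\cC)=\cZ(\cA)\otimes_\cP\cZ(\cA'^{\rev})=\cZ(\cA).
\]
It is monoidal, and keeps underlying objects and half-braidings with $p(\cB)$. The forgetful functor from its target to $\cC$ is conservative on a semisimple category, hence faithful on homotopy categories. So $r$ preserves braidings. The category $\cE$ acts centrally on $\cC$, which gives the last assertion.

Let $z$ be in the image of $r$ and $X\in\cP$. Consider the isomorphism $p(X\boxtimes\one)\simeq p(\one\boxtimes X)$. It intertwines the half-braidings of these two objects with $p(z\boxtimes\one)$, because it is a morphism of $\cB$-bimodule functors. It also intertwines the half-braidings of $p(z\boxtimes\one)$ with these two objects, because those are natural on $\cC$. It thus intertwines the double braidings, and the double braiding of $z\boxtimes\one$ with $\one\boxtimes X$ is trivial.
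\end{proof}

\section{Curved modules over quantum Borel algebras}

\subsection{Notations}\leavevmode

\notations{We fix $d\geq2$ and $m\geq1$, and set $N=md+1$. We fix a primitive $2d$-th root of unity $\xi$ and set $\zeta=\xi^{-2}$.}

Let $P=\ZZ^N$, with basis $(\epsilon_i)$ and standard scalar product. We write $|\nu|$ for the sum of the coordinates of $\nu$, and set $Q=\{\nu\mid|\nu|=0\}$, $\alpha_i=\epsilon_i-\epsilon_{i+1}$ and $\rho=(N-1,\ldots,1,0)$. Let $\Lambda=Q/dQ$. The characters of $\Lambda$ are the $\mu\mapsto\zeta^{\langle\mu,x\rangle}$, for $x\in(\ZZ/d\ZZ)^N$ taken modulo $(1,\ldots,1)$. Since $N\equiv1\bmod d$, we identify them with the elements of
\[
\Psi=\{x\in(\ZZ/d\ZZ)^N\mid|x|=|\rho|\}.
\]
For $f\in\CC[P]$, we denote by $f(x)$ its value at $e^\mu=\zeta^{\langle\mu,x\rangle}$. Representing residues by $0,\ldots,d-1$, let $\ell(x)$ be the number of pairs $i<j$ with $x_i<x_j$, and let $\varepsilon(x)=(-1)^{\ell(x)}$.

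A subset $I$ of $\{1,\ldots,N-1\}$ defines a Levi subalgebra $\mathfrak{l}_I$ of $\mathfrak{gl}_N$, with Weyl group $W_I$, positive roots $\Phi_I^+$ and root lattice $Q_I$. The orbits of $W_I$ on $\{1,\ldots,N\}$ are the \emph{blocks} of $I$. We only consider subsets whose blocks have at most $d$ elements. We say that $x$ is \emph{$I$-regular} if its coordinates are distinct modulo $d$ in each block, and \emph{singular} otherwise. Set
\[
\Eu_I=\prod_{\alpha\in\Phi_I^+}(1-e^\alpha),\qquad a_I(x,x')=\sum_{w\in W_I}\sgn(w)\zeta^{-\langle wx,x'\rangle},
\]
\[
E_I(x)=\varepsilon(x)a_I(\rho,x)=\varepsilon(x)\zeta^{-\langle\rho,x\rangle}\Eu_I(x).
\]
The function $E_I$ is $W_I$-invariant, and is non-zero exactly on $I$-regular elements.

\subsection{The categories $\cA_I$}

Endow $Q$-graded vector spaces with the braiding $\xi^{\langle\mu,\nu\rangle}$. The subgroup $dQ$ is transparent and Tannakian, and the de-equivariantization $\cP_0$ is a pointed braided fusion category with simple objects $\CC_\mu$, $\mu\in\Lambda$. Let $\cP$ be $\cP_0$ with the inverse braiding. Its double braiding is $\zeta^{\langle\mu,\nu\rangle}$.

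Let $U_I$ be the algebra with generators $F_i$ of degree $-\alpha_i$, for $i\in I$, subject to the quantum Serre relations at $\xi$. It is a Hopf algebra for the braiding of $\cP_0$, the $F_i$ being primitive. By the quantum binomial formula and the Serre relations, $F_i^d$ is primitive and commutes with $U_I$ in the braided sense. In $\cP_0$ it has degree $0$, so
\[
w_I=\sum_{i\in I}F_i^d
\]
is a central primitive element. A \emph{curved module} is a finite dimensional $\ZZ/2\ZZ$-graded $U_I$-module in $\cP_0$, killed by a power of the augmentation ideal, together with an odd endomorphism $\delta$ such that $\delta^2=w_I$. As $w_I$ is primitive, curved modules form a rigid monoidal $\ZZ/2\ZZ$-graded dg category. The totalizations of short exact sequences generate a tensor ideal.

\begin{definition}
The category $\cA_I$ is the ind-completion of the dg quotient of the category of curved modules by this ideal. We write $\Gamma=\Hom_{\cA_I}(\one,-)$.
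\end{definition}

It is rigid, with pivotal element $\xi^{\langle2\rho,\cdot\rangle}$. We always use left traces (the negative traces of \cite{La1}), so that $\dim\CC_\mu=\zeta^{\langle\mu,\rho\rangle}$. The trivial modules give a braided functor $\cP\to\cZ(\cA_I)$. For $J\subseteq I$, the quotient map $U_I\to U_J$ sends $w_I$ to $w_J$, and inflation is a monoidal functor
\[
\iota\colon\cA_J\longrightarrow\cA_I.
\]
These functors are strictly transitive, and strictly compatible with $\cP$ and with the pivotal structures. We have $\cA_\emptyset=\cP$, and $\cA_{\{i\}}$ is the stable category of $\CC[F_i]/(F_i^d)$ in $\cP_0$.

\begin{lemma}\label{lem:proper}
The category $\cA_I$ is proper and generated by the $\CC_\mu$. We have $\Gamma(\one)=\KK$, and $\Gamma(\CC_\mu)=0$ unless $\mu$ is in the image of $Q_I$. In $\ZZ[\Lambda]$, we have $\sum_\mu\sdim\Hom(\CC_\mu,\one)e^\mu=\Eu_I$.
\end{lemma}

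\begin{proof}
Filtering by powers of the augmentation ideal shows that the $\CC_\mu$ generate. By \cite[Sections 4.6, 5.5 and 6.4]{Po}, the complex $\bigoplus_\mu\Hom(\CC_\mu,\one)$ is the cobar complex of the graded dual of $U_I$, with an additional term in the differential which pairs one factor with $w_I$. This term lowers the height. The filtration by height shows that the cohomology is a subquotient of $\Ext_{U_I}(\CC,\CC)$, with the same $\Lambda$-graded Euler characteristic. For the PBW filtration, $U_I$ degenerates to a skew polynomial algebra on the root vectors \cite[Proposition 1.7]{DK}; if $d=2$, it is already such an algebra. So $\Ext_{U_I}(\CC,\CC)$ is a subquotient of an exterior algebra on generators of weights $\alpha\in\Phi_I^+$, again with the same Euler characteristic. Finally, a non-empty sum of distinct roots of $\Phi_I^+$ is not in $dQ$, since its first non-zero coordinate lies between $1$ and $d-1$.
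\end{proof}

\subsection{Tilting modules}

Let $V$ be a finite dimensional module over Lusztig's quantum group $\mathcal{U}_\xi(\mathfrak{l}_I)$, and let $\nu\in P$ be such that $V(\nu)=V\otimes\CC_\nu$ has its weights in $Q$. The $F_i^d$ act by zero, so $V(\nu)$ is a curved module with $\delta=0$. It is the restriction of a module over the Drinfeld double, as in \cite{La1}. The quasi-$R$-matrix
\[
\Theta=\prod_{\alpha\in\Phi_I^+}\sum_{k\geq0}\xi^{k(k-1)/2}(\xi-\xi^{-1})^kE_\alpha^{(k)}\otimes F_\alpha^k
\]
has divided powers in its first factor only. It therefore acts on $V(\nu)\otimes M$ for every $U_I$-module $M$, and satisfies there the usual identities \cite[Section 1.7]{La1}. Follow it by the flip and by multiplication by $\xi^{\langle\kappa-\nu,\mu\rangle}$, where $\kappa$ is the weight in $V$ and $\mu$ the weight in $M$. This is a half-braiding, and its double braiding with $\CC_\mu$ is $\zeta^{\langle\mu,\nu\rangle}$. It thus descends to $\cP_0$, and makes $V(\nu)$ an object of $\cZ(\cA_I)$.

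We say that $V(\nu)$ is \emph{balanced} if $\nu\in dP$. Balanced objects form a braided category $\cE$ which centralizes $\cP$ at the level of modules, so we get a braided functor $\cE\boxtimes\cP\to\cZ(\cA_I)$. In particular, they are centered endofunctors of $\cA_I$.

For $\lambda$ dominant for $\mathfrak{l}_I$, let $V_\lambda$ be the indecomposable tilting module of \emph{lowest} weight $-\lambda$. Let $C_I$ be the set of dominant $\lambda$ with $\langle\lambda+\rho,\alpha\rangle<d$ for all $\alpha\in\Phi_I^+$. We recall the following facts, see \cite{AP}.
\begin{itemize}
\item Tilting modules are stable under tensor products and duals, and the $\ch V_\lambda$ form a basis of $\ZZ[P]^{W_I}$. Each $V_\lambda$ is a summand of a tensor product of exterior powers of the vector representations of the blocks and of inverses of determinants.
\item If $\lambda\in C_I$, then $V_\lambda$ is simple and its character is given by Weyl's formula. For $\lambda,\lambda'\in C_I$, the trivial module is a summand of $V_{\lambda'}\otimes V_\lambda^*$ with multiplicity $\delta_{\lambda,\lambda'}$.
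\item If $\lambda\notin C_I$, then $V_\lambda$ is a summand of $V\otimes V_\kappa$ with $V$ tilting and $\kappa+\rho$ singular. This follows by translation from a lower wall of the alcove of $\lambda$.
\end{itemize}
Let $z=V(\nu')$ be balanced. On $V_\lambda(\nu)$, the map $\omega_z$ comes from the local ring $\End(V_\lambda)$, and on the lowest weight vector only the constant term of $\Theta$ contributes to it. So on $V_\lambda(\nu)$ we have
\begin{equation}\label{eq:eigen}
\omega_{\CC_\mu}=\zeta^{\langle\mu,\nu+\rho\rangle}\qquad\text{and}\qquad\omega_z=(\ch V)(\lambda+\rho)+\text{nilpotent}.
\end{equation}

\subsection{The center of $\cA_I$}

The classes of the $\CC_\mu$ give an action of $\Lambda$ on $L\one$. Let $L\one=\bigoplus_{x\in\Psi}M_{x,x}$ be the decomposition into eigenspaces, and set $M_{x,y}=\CC_{y-x}\otimes M_{x,x}$. We have
\[
L\CC_\nu=\bigoplus_{y\in\Psi}M_{y-\nu,y},
\]
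so these compact objects generate $\cZ(\cA_I)$. By (T3), $\omega_{\CC_\mu}$ acts on $M_{x,y}$ by $\zeta^{\langle\mu,y\rangle}$. If $z$ centralizes $\cP$ and its class in $K_0(\cA_I)$ is the image of $f\in\ZZ[\Lambda]$, then
\begin{equation}\label{eq:omega}
\omega_z\text{ acts on }M_{x,y}\text{ by }f(x).
\end{equation}
The characters of balanced objects separate the $W_I$-orbits of $\Psi$. So $\cZ(\cA_I)$ is a direct sum of orthogonal subcategories indexed by the pairs $(W_Ix,y)$, which we call \emph{labels}. By (T3), the functor $\iota_*$ commutes with the $\omega_{\CC_\mu}$, hence sends $M_{x,y}$ to $M_{x,y}$.

\begin{lemma}\label{lem:reflection}
We have $M_{s_ix,y}\simeq M_{x,y}[1]$ for $i\in I$, and $M_{x,y}=0$ if $x$ is singular.
\end{lemma}

\begin{proof}
Suppose first that $I=\{i\}$. The module $\CC[F_i]/(F_i^d)$ is zero in $\cA_I$, and has class $\sum_{k=0}^{d-1}e^{-k\alpha_i}$. Hence $M_{x,y}=0$ if $x_i=x_{i+1}$.

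Now let $x_i-x_{i+1}\equiv k$ with $0<k<d$. Let $V$ be the Weyl module of highest weight $k\epsilon_i$, and choose $\nu$ with $|\nu|=-k$ and $y-\nu\equiv x+k\epsilon_{i+1}\bmod d$. The part of $L(V(\nu))=V(\nu)\otimes L\one$ with second label $y$ is $V(\nu)\otimes M_{y-\nu,y-\nu}$, which is zero since $y-\nu$ is singular. The filtration of $V(\nu)$ by weights gives a filtration of this zero object with quotients $M_{x-a\alpha_i,y}$, $0\leq a\leq k$. Only $a=0$ and $a=k$ have first label $\{x,s_ix\}$. Projecting on this label, we obtain $M_{s_ix,y}\simeq M_{x,y}[1]$.

For general $I$, we apply $\iota_*$ to these two results. A singular $x$ is $W_I$-conjugate to an element with $x_i=x_{i+1}$ for some $i\in I$, which ends the proof.
\end{proof}

\begin{lemma}\label{lem:exc}
We have $V_\lambda(\nu)=0$ in $\cA_I$ if $\lambda\notin C_I$. The category $\cA_I$ has a finite full exceptional collection consisting of objects $V_\lambda(\nu)$.
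\end{lemma}

\begin{proof}
For $z\in\cZ(\cA_I)$ we have $\Gamma(z)=\bigoplus_x\Hom(M_{x,x},z)$. By \eqref{eq:eigen} and Lemma \ref{lem:reflection},
\begin{equation}\label{eq:linkage}
\Gamma(V_\lambda(\nu))=0\text{ unless $\lambda+\rho$ and $\nu+\rho$ are regular and $W_I$-conjugate in $\Psi$}.
\end{equation}
If $\lambda+\rho$ is singular, $V_\lambda(\nu)$ is thus orthogonal to all the generators, and is zero. The first assertion follows.

By Lemma \ref{lem:proper}, $\cA_I$ is a finite direct sum of translates of the subcategory generated by the $\CC_\mu$, $\mu\in Q_I$. It suffices to treat this subcategory. Let $B$ be the set of $\nu\in P$ such that each $\nu_i$ lies between $0$ and the number of indices larger than $i$ in the block of $i$. Consider the finitely many $V_\lambda(\nu)$ with $\lambda\in C_I$, $\nu\in B$ and weights in $Q_I$. We have
\[
\Hom(V_\lambda(\nu),V_{\lambda'}(\nu'))=\Gamma\big((V_{\lambda'}\otimes V_\lambda^*)(\nu'-\nu)\big).
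\]
If $\nu'_i<\nu_i$ at the last index $i$ where they differ, then $\nu'-\nu+\rho$ has equal coordinates at $i$ and $i+\nu_i-\nu'_i$, and this complex is zero. If $\nu=\nu'$, the summands $V_\kappa$ of $V_{\lambda'}\otimes V_\lambda^*$ which are non-zero in $\cA_I$ have $\kappa\in C_I\cap Q_I$. For these, \eqref{eq:linkage} requires $\kappa+\rho\in W_I\rho+dQ_I$, that is $\kappa=0$. The complex is then $\KK$ if $\lambda=\lambda'$ and zero otherwise. So the collection is exceptional.

For fullness, we show that the $V\otimes\CC_\nu$, with $V$ tilting and $\nu\in B$, generate the bounded derived category of finite dimensional $P$-graded $U_I$-modules as a thick subcategory. We can argue one block at a time, say $\{1,\ldots,a\}$, by induction on $a$. Let $V$ be its vector representation and $V'\subset V$ that of $\{2,\ldots,a\}$. There are exact sequences
\[
\textstyle0\longrightarrow\bigwedge^kV'\longrightarrow\bigwedge^kV\longrightarrow\CC_{\epsilon_1}\otimes\bigwedge^{k-1}V'\longrightarrow0.
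\]
The thick subcategory generated by the twists of tilting modules by the $\CC_{k\epsilon_1}$, $k\in\ZZ$, is monoidal. By these sequences, it contains the $\bigwedge^kV'$ and the inverse of the determinant of $V'$, hence all the tilting modules of the smaller block. Splicing the sequences gives an exact complex with terms $\bigwedge^kV\otimes\CC_{(a-k)\epsilon_1}$, whose two ends are invertible. So the twists with $0\leq k<a$ generate the same subcategory, and the induction hypothesis concludes.
\end{proof}

For a regular orbit $W_Ix$ in $\Psi$, choose $\lambda\in C_I$ such that $\lambda+\rho$ lifts an element $x$ of the orbit, and $\nu\in dP$ with $|\nu|=|\lambda|$. Set
\[
Z_x=V_\lambda(\nu)[\ell(x)+\ell(\rho)].
\]

\begin{theorem}\label{thm:center}
The category $\cA_I$ is separable. The simple objects of its center are, up to shift, the $M_{x,y}$, where $y\in\Psi$ and $x$ runs over representatives of the regular $W_I$-orbits. The centralizer $\cD_I$ of $\cP$ is the part with second label $\rho$, and its simple objects are the $Z_x$, up to shift.
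\end{theorem}

\begin{proof}
By Lemma \ref{lem:exc}, $\cA_I$ is smooth, $\End(L\one)=\KK\otimes K_0(\cA_I)$, and $K_0(\cA_I)$ is a quotient of $\ZZ[\Lambda]$. So $\End(M_{x,y})$ is $\KK$ or $0$. By Lemma \ref{lem:proper}, the right adjoint of $\cP\to\cA_I$ sends the class of $f\in\ZZ[\Lambda]$ to $f\Eu_I$. Hence the idempotent of $\CC[\Lambda]$ attached to a regular $x$ is non-zero in $\CC\otimes K_0(\cA_I)$, and $M_{x,y}\neq0$. With Lemma \ref{lem:reflection}, we see that $\cZ(\cA_I)$ is generated by orthogonal compact objects with endomorphism algebra $\KK$, indexed as stated.

The unit has label $(W_I\rho,\rho)$ and $\Hom(M_{\rho,\rho},\one)=\Gamma(\one)=\KK$, so it is simple. The double braiding of $\CC_\mu$ with $M_{x,y}$ is $\zeta^{\langle\mu,y-\rho\rangle}$, which identifies $\cD_I$. The object $Z_x$ has label $(W_Ix,\rho)$. As in the previous proof, the part of $Z_x\otimes Z_x^*$ with the label of the unit is $\one$, so $Z_x$ is simple.
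\end{proof}

\subsection{Induction and restriction}

The functors $\iota_*$ and $\iota^*$ preserve the second label, so they restrict to the categories $\cD_I$. To write them as matrices, we need compatible choices of simple objects. For $x$ regular, let $M^I_x=M_{x,\rho}[\ell(x)]\in\cD_I$, and let $x^I$ be the element of $W_Ix$ which is decreasing on each block. We have $\iota_*M_x^J=M_x^I$, and $M_x^I\simeq M^I_{x^I}$ by Lemma \ref{lem:reflection}.

\begin{lemma}\label{lem:gauge}
One can choose isomorphisms $\theta_x^I\colon M_x^I\to M^I_{x^I}$, equal to the identity if $x=x^I$, such that $\theta^I_x=\theta^I_{x^J}\circ\iota_*\theta^J_x$ whenever $J\subseteq I$ and $x$ is $I$-regular.
\end{lemma}

\begin{proof}
We omit $\iota_*$, which is bijective on the spaces of morphisms involved, and use induction on $\ell(x)$. Let $D=\{i\mid x_i<x_{i+1}\}$. Then $x$ is $D$-regular, and $\ell(x^I)<\ell(x)$ if $I$ meets $D$, while $x^I=x$ otherwise. Suppose that $D\neq\emptyset$ and choose $\theta_x^D$ arbitrarily. For $\emptyset\neq J\subseteq D$, define $\theta_x^J$ by the required relation for $J\subseteq D$. For any other $I$ meeting $D$, define $\theta_x^I$ by the relation for $I\cap D\subseteq I$.

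If $\emptyset\neq J'\subseteq J\subseteq D$, the induction hypothesis gives
\[
\theta^D_{x^J}\theta^J_x=\theta^D_{x^{J'}}\theta^{J'}_x=\theta^D_{x^J}\theta^J_{x^{J'}}\theta^{J'}_x,
\]
so the relation holds for $J'\subseteq J$. Taking $J=I\cap D$ and composing with $\theta^I_{x^J}$, we obtain it for $J'\subseteq I$. Finally, let $J\subseteq I$ be arbitrary and $J'=J\cap D$. There is nothing to prove if $J'$ is empty. Otherwise $\theta_x^I=\theta^I_{x^{J'}}\theta_x^{J'}=\theta^I_{x^J}\theta^J_{x^{J'}}\theta_x^{J'}=\theta^I_{x^J}\theta_x^J$.
\end{proof}

With these identifications, $\cD_I$ has one simple object $M_O$ for each regular $W_I$-orbit $O$. For $J\subseteq I$ and a regular $W_J$-orbit $o$, we have $\iota_*M_o=M_{W_Io}$, which is zero if $W_Io$ is singular, and $\iota^*M_O=\bigoplus_{o\subseteq O}M_o$. These equalities are transitive in $J\subseteq I$.

\begin{proposition}\label{prop:four}
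Let $J\subseteq I$. The centered bimodule functors $\iota\colon\cA_J\to\cA_I$ and $\mul\colon\cA_I\otimes_{\cA_J}\cA_I\to\cA_I$ and their right adjoints are finite. For regular orbits $o\subseteq O$:
\begin{enumerate}
\item $\Tr(\iota)\colon M_o\to\iota^*\iota_*M_o$ is the inclusion of the summand $M_o$, and $\Tr(\iota^R)$ is $E_I(o)/E_J(o)$ times the projection on it;
\item $\Tr(\mul)\colon\iota_*\iota^*M_O=\bigoplus_{o\subseteq O}M_O\to M_O$ is the sum, and the component of $\Tr(\mul^R)$ at $o$ is $E_J(o)/E_I(o)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The categories are smooth and proper by Lemma \ref{lem:finite}, so the adjoints are finite. The formulas for $\iota$ and $\mul$ are (T2). The map $\Tr(\iota^R)$ is a multiple of the projection, and the factor is the action of $\omega_z$ for $z=\iota^R\iota$. This object centralizes $\cP$. If $f$ is its class, applying the right adjoint of $\cP\to\cA_J$ gives $f\Eu_J=\Eu_I$. By \eqref{eq:omega}, the factor is $E_I(o)/E_J(o)$. Taking right adjoints in the zigzag identities for $\iota$ and $\mul$ gives zigzag identities for $\mul^R$ and $\iota^R$. Their traces satisfy the same identities, and this determines $\Tr(\mul^R)$.
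\end{proof}

\section{The asymptotic category and Malle's $\mathbb{Z}$-modular datum}

\subsection{Set up}\leavevmode

\notations{From now on, $W=G(d,1,n)$ and $m\geq n$.}

We follow \cite{Ma}, see also \cite[Section 3]{Cu} and \cite[Section 5]{La1}. Let $\pi\colon\{1,\ldots,N\}\to\mathbb{N}$ be weakly increasing, with fibers of size at most $d$, and let $I=I(\pi)$ have these fibers as blocks. A regular orbit $W_Ix$ in $\Psi$ is a \emph{$d$-symbol}, whose row $j\in\ZZ/d\ZZ$ is $\{\pi(i)\mid x_i=j\}$. Let $\pi_0$ have the values $0^d,\ldots,(m-1)^d,m$, and set $I_0=I(\pi_0)$. The families $\cF$ of $W$ correspond to the $\pi$ with $\sum_i(\pi(i)-\pi_0(i))=n$, and $\cF$ is the set of regular $W_I$-orbits. The special symbol is the orbit of $\rho$. The Fourier matrix and the eigenvalues of the Frobenius satisfy
\begin{equation}\label{eq:malle}
\frac{\mathbb{S}_{x,x'}}{\mathbb{S}_{\rho,\rho}}=\varepsilon(x)\varepsilon(x')\frac{a_I(x,x')}{a_I(\rho,\rho)}\qquad\text{and}\qquad\Fr(x)=\prod_{i=1}^N\xi^{x_i^2+dx_i-\rho_i^2-d\rho_i}.
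\end{equation}
Using reduced symbols, or another order on the entries, only conjugates the first matrix by a diagonal matrix of signs. This amounts to shifting some of the $Z_x$.

The set $\Irr(W)\cap\cF$ consists of the symbols with $m+1$ entries in row $0$ and $m$ entries in the other rows. These rows are the $\beta$-sets of a $d$-partition of $n$. The orbit of $\rho$ is the only regular orbit for $I_0$, and corresponds to the empty $d$-partition. A \emph{standard tableau} $t$ of shape $\chi$ is a way of reaching $\chi$ from it in $n$ steps, the $k$-th of which raises an entry $c_k$ of some row $j_k$ to $c_k+1$. We call $u=(c_1,\ldots,c_n)$ the \emph{type} of $t$.

\subsection{The category $\cJ_\cF$}

A type $u$ determines maps $\pi_0,\pi_1,\ldots,\pi_n=\pi$, where $\pi_k$ differs from $\pi_{k-1}$ only at the last index $p_k$ with $\pi_{k-1}(p_k)=c_k$. Let $I_k=I(\pi_k)$ and $J_k=I_{k-1}\cap I_k$. Then $\{p_k\}$ is a block of $J_k$. We define the centered $(\cA_{I_0},\cA_I)$-bimodules
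\[
\cB_u=\cA_{I_0}\otimes_{\cA_{J_1}}\cA_{I_1}\otimes_{\cA_{J_2}}\cdots\otimes_{\cA_{J_n}}\cA_{I_n}\qquad\text{and}\qquad\cB_\cF=\bigoplus_u\cB_u,
\]
where $u$ runs over the types of the standard tableaux with shape in $\cF$. They are smooth and proper by Lemma \ref{lem:finite} and Theorem \ref{thm:center}.

\begin{definition}
The \emph{asymptotic category} $\cJ_\cF$ is the monoidal category of centered bimodule endofunctors of $\cB_\cF$.
\end{definition}

Let $M_0$ be the simple object of $\cD_{I_0}$. The object $\Tr(\cB_u)M_0$ has one summand $M_{O_n}$ for each chain of regular orbits $O_0\supseteq o_1\subseteq O_1\supseteq\cdots\subseteq O_n$, where $O_k$ is a $W_{I_k}$-orbit and $o_k$ a $W_{J_k}$-orbit. Choosing $o_k$ in $O_{k-1}$ amounts to choosing the coordinate $j_k=x_{p_k}$, so these chains are the standard tableaux of type $u$. If $V^\chi$ is the vector space with basis $(v_t)$ indexed by the standard tableaux of shape $\chi$, we obtain
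\begin{equation}\label{eq:tableaux}
\Tr(\cB_\cF)M_0=\bigoplus_{\chi\in\Irr(W)\cap\cF}V^\chi\otimes M_\chi.
\end{equation}
In particular, $\cB_\cF\neq0$.

\subsection{Comparison of the center with Malle's datum}

\begin{theorem}\label{thm:fourier}
The category $\cJ_\cF$ is derived multifusion, and there is an equivalence $\cZ(\cJ_\cF)\simeq\cD_I$ which is braided on homotopy categories. The $S$-matrix of the $Z_x$ is $\mathbb{S}/\mathbb{S}_{\rho,\rho}$, the twist of $Z_x$ is $\Fr(x)$, and $\omega_{Z_x}$ acts on $M_{x'}$ by $\mathbb{S}_{x,x'}/\mathbb{S}_{\rho,x'}$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:center}, $\cZ(\cA_{I_0})=\cP$. So Proposition \ref{prop:relative} embeds the center of $\cC=\cA_I\otimes_\cP\cA_{I_0}^\rev$ in $\cD_I$. The image contains the balanced objects, hence is $\cD_I$. Thus $\cC$ is separable, and we apply Proposition \ref{prop:morita} to $\cJ_\cF=\End_\cC(\cB_\cF)$.

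By \eqref{eq:omega} and Weyl's formula, $\omega_{Z_x}$ acts on the simple objects with first label $W_Ix'$ by
\[
\varepsilon(x)\varepsilon(\rho)\frac{a_I(x,x')}{a_I(\rho,x')}=\frac{\mathbb{S}_{x,x'}}{\mathbb{S}_{\rho,x'}}.
\]
In particular $\dim Z_{x'}=\mathbb{S}_{x',\rho}/\mathbb{S}_{\rho,\rho}$, and the entry of the $S$-matrix is the product of these two numbers. The twist is the left partial trace of the braiding. On the lowest weight vector of $V_\lambda(\nu)$, it is $\xi^{\langle\lambda,\lambda+2\rho\rangle-\langle\nu,\nu+2\rho\rangle}$. As $\nu\in dP$, we have $\xi^{-\langle\nu,\nu+2\rho\rangle}=\xi^{d|\nu|}=\xi^{d|\lambda|}$, and we find $\Fr(x)$ by \eqref{eq:malle}.
\end{proof}

\begin{remark}\label{rk:witt}
Let $n=1$, let $d\geq5$ be odd and let $\cF$ be the non-trivial family. Then $\cD_I$ contains a Galois conjugate of the adjoint part of the category of $\mathfrak{sl}_2$ at level $d-2$, which is non-degenerate and has pointed centralizer. This category has infinite order in the Witt group \cite[Section 6.4]{DMNO}. Pointed classes are torsion, as is the kernel of the map to the super Witt group \cite{DMNO,DNO}. So $\cD_I$ is not the center of a multifusion category or supercategory.
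\end{remark}

\section{The Grothendieck ring and the Hecke algebra}

By (T1) and \eqref{eq:tableaux}, the map $F\mapsto\Tr(F)$ defines a ring morphism
\[
K_0(\cJ_\cF)\longrightarrow\prod_{\chi\in\Irr(W)\cap\cF}\End_\CC(V^\chi).
\]
We denote its image by $K_\cF$. Right multiplication by a balanced object of $\cZ(\cA_I)$ is an object of $\cJ_\cF$. So by \eqref{eq:omega},
\begin{equation}\label{eq:central}
(f(\chi))_\chi\in K_\cF\qquad\text{for all }f\in\ZZ[Q]^{W_I}.
\end{equation}

\subsection{Some elements of $K_\cF$}

Let $s_kt$ be obtained from $t$ by exchanging the steps $k$ and $k+1$. We set $v_{s_kt}=0$ if this is not a standard tableau.

\begin{proposition}\label{prop:generators}
The ring $K_\cF$ contains the projection $e_u$ on the tableaux of type $u$, the operators $X_k\colon v_t\mapsto\zeta^{j_k}v_t$ for $1\leq k\leq n$, and for $1\leq k<n$ the operator $\psi_k$ given by
\[
\psi_kv_t=\begin{cases}
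(1-\zeta^{j_{k+1}-j_k})^{-1}v_t+(1-\zeta^{j_k-j_{k+1}})^{-1}v_{s_kt}&\text{if }c_{k+1}=c_k,\\
(1-\zeta^{j_k-j_{k+1}})v_{s_kt}&\text{if }c_{k+1}=c_k+1,\\
v_{s_kt}&\text{otherwise.}
\end{cases}
\]
\end{proposition}

\begin{proof}
The projection on $\cB_u$ gives $e_u$. The one dimensional module of weight $\epsilon_{p_k}-(1,\ldots,1)$ gives a balanced object of $\cZ(\cA_{J_k})$, which we insert in the $k$-th tensor product. By \eqref{eq:omega}, its trace is $\zeta^{-|\rho|}X_ke_u$, and $\zeta^{|\rho|}=\pm1$.

If $s_ku$ is not the type of a standard tableau, then $\psi_ke_u=0$. Otherwise $p_k\neq p_{k+1}$, and $J=J_k\cap J_{k+1}$ is the same for $u$ and $s_ku$. Let $\cB'$ be obtained from $\cB_u$ by replacing $\otimes_{\cA_{J_k}}\cA_{I_k}\otimes_{\cA_{J_{k+1}}}$ with $\otimes_{\cA_J}$, and let $\varphi_u\colon\cB'\to\cB_u$ insert the unit of $\cA_{I_k}$. This functor is the composite of $\iota$ for $J\subseteq I_k$ and of $\mul$ for $J\subseteq J_k$ and $J\subseteq J_{k+1}$.

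The summands of $\Tr(\cB')M_0$ are indexed by chains in which $o_k,O_k,o_{k+1}$ are replaced by a single $W_J$-orbit $o$. This orbit is determined in $O_{k-1}$ by its coordinates at $p_k$ and $p_{k+1}$. By Proposition \ref{prop:four}, $\Tr(\varphi_u)$ sends such a chain to the tableau $t$ whose rows $j_k$ and $j_{k+1}$ are these coordinates if $o$ is $I_k$-regular, and to zero otherwise. The map $\Tr(\varphi_u^R)$ kills the tableaux which are not obtained in this way, and sends $t$ back to its chain with coefficient
\[
\frac{E_{I_k}E_J}{E_{J_k}E_{J_{k+1}}}(o)=\prod_{\alpha}(1-e^\alpha)(o),\qquad\alpha\in\Phi^+_{I_k}\setminus(\Phi^+_{J_k}\cup\Phi^+_{J_{k+1}}).
\]
If $c_{k+1}\neq c_k+1$, each block of $I_k$ is a block of $J_k$ or of $J_{k+1}$. The product is then empty, and chains correspond bijectively to tableaux. If $c_{k+1}=c_k+1$, then $p_k$ and $p_{k+1}$ are the first and last elements of a block of $I_k$. The product is $1-\zeta^{j_k-j_{k+1}}$, and the chains and tableaux which do not correspond are those with $j_k=j_{k+1}$. Hence, for $c_k\neq c_{k+1}$, the trace of $\varphi_{s_ku}\circ\varphi_u^R$ is $\psi_ke_u$.

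If $c_k=c_{k+1}$, then $p_{k+1}=p_k-1$, and $I_{k-1}\cap I_{k+1}$ is obtained from $J$ by merging these two indices into a block. With $\mul$ the functor attached to $J\subset I_{k-1}\cap I_{k+1}$, the trace of $\varphi_u\circ\mul^R\circ\mul\circ\varphi_u^R$ is $\psi_ke_u$.
\end{proof}

\subsection{A trace form}

Consider the following non-degenerate trace on $\prod_\chi\End_\CC(V^\chi)$:
\[
\tau=\sum_{\chi\in\Irr(W)\cap\cF}\frac{E_I(\chi)}{E_{I_0}(\rho)}\tr_{V^\chi}.
\]

\begin{proposition}\label{prop:tau}
There is a compact object $G_0$ of $\cJ_\cF$ such that $\tau(\Tr F)=\sdim\Hom(G_0,F)$ for all compact $F$. In particular $\tau(K_\cF)\subseteq\ZZ$. For every compact $G$, the form $\sdim\Hom(G,-)$ factors through $K_\cF$.
\end{proposition}

\begin{proof}
Let $\overline{\cB}_\cF$ be defined as $\cB_\cF$, with the factors in the opposite order. Applying alternately $\mul^R$ for $J_k\subseteq I_{k-1}$ and $\iota$ for $J_k\subseteq I_k$, for $k=1,\ldots,n$, and summing over $u$, we get a finite centered functor
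\[
\eta\colon\cA_{I_0}\longrightarrow\cB_\cF\otimes_{\cA_I}\overline{\cB}_\cF.
\]
Using $\mul$ and $\iota^R$ instead, we get a functor $\eta'$ in the opposite direction. By the zigzag identities, $\eta$ is the unit of a duality. So $F\mapsto\widehat{F}=(F\otimes1)\circ\eta$ is fully faithful on $\cJ_\cF$.

By Proposition \ref{prop:relative}, the centered endofunctors of $\cA_{I_0}$ form the category $\cD_{I_0}$, which is that of $\KK$-modules. The trace of a finite one acts on $M_0$ by its Euler characteristic. Hence $\sdim\Hom(G,F)$ is the scalar by which $\Tr(\widehat{G}^R)\Tr(\widehat{F})$ acts on $M_0$, which proves the last assertion.

The finite functor $F\mapsto\eta'\circ\widehat{F}$ from $\cJ_\cF$ to $\KK$-modules has a finite left adjoint, so it is of the form $\Hom(G_0,-)$. By Proposition \ref{prop:four}, $\Tr(\eta'\circ\widehat{F})$ is the sum of the diagonal entries of $\Tr(F)$, where the entry at a tableau of shape $\chi$ has weight
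\[
\prod_{k=1}^n\frac{E_{J_k}(o_k)}{E_{I_{k-1}}(O_{k-1})}\cdot\frac{E_{I_k}(O_k)}{E_{J_k}(o_k)}=\frac{E_I(\chi)}{E_{I_0}(\rho)}.\qedhere
\]
\end{proof}

\subsection{The Hecke algebra}

The $\cO$-algebra $\cH$ has generators $T_0,\ldots,T_{n-1}$, subject to the braid relations of type $B_n$ and to
\[
(T_0-q)(1+T_0+\cdots+T_0^{d-1})=0,\qquad(T_k-q)(T_k+1)=0\quad(k\geq1).
\]
We recall three results about it. First, by \cite{AK}, $\CC(q)\otimes\cH\simeq\prod_\chi\End(\CC(q)\otimes V^\chi)$. With $y_k=q^{c_k-m+1}\zeta^{j_k}$, the action is given by
\begin{equation}\label{eq:seminormal}
T_0v_t=y_1v_t,\qquad T_kv_t=\frac{(q-1)y_{k+1}}{y_{k+1}-y_k}v_t+g(y_k,y_{k+1})v_{s_kt}.
\end{equation}
Here $g$ may be any function which satisfies, for $y'/y\notin\{1,q^{\pm1}\}$,
\begin{equation}\label{eq:g}
g(y,y')g(y',y)=\frac{(qy-y')(y-qy')}{(y-y')^2}.
\end{equation}
Indeed, the quotient $h$ of two such functions, extended by $1$, satisfies $h(y,y')h(y',y)=1$. One passes from one action to the other by rescaling $v_t$ by the product of the $h(y_k,y_l)$ over $k<l$ with $y_k>y_l$, for some total order.

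Second, by \cite{MM}, $\cH$ is a symmetric $\cO$-algebra, with form $\mathbf{t}=\sum_\chi s_\chi^{-1}\tr_{V^\chi}$. Third, the Schur elements $s_\chi$ are given by Malle's formula for unipotent degrees \cite{Ma,GIM}. If $\chi=W_Ix\in\cF$, it reads
\[
s_\chi^{-1}=\kappa\,u_\cF\,\varepsilon(x)\prod_{i<j}\big(q^{\pi(j)}\zeta^{x_j}-q^{\pi(i)}\zeta^{x_i}\big).
\]
Here $\kappa\in\CC$ depends only on $d$ and $m$, and $u_\cF$ is a product of integral powers of $q$ and of polynomials $q^k-1$ which depends only on $\cF$. We factor out the first term of each bracket, and absorb a power of $q$ in $u_\cF$. Since $j-1\equiv-\rho_j\bmod d$, we get
\begin{equation}\label{eq:schur}
s_\chi^{-1}=\kappa E_I(\chi)z_\cF(\chi),\qquad\text{where}\quad z_\cF=u_\cF\prod_{\pi(i)<\pi(j)}\big(1-q^{\pi(i)-\pi(j)}e^{\epsilon_i-\epsilon_j}\big).
\end{equation}
So $f_\chi^{-1}=\kappa E_I(\chi)$. The case $n=0$ gives $\kappa=E_{I_0}(\rho)^{-1}$, and therefore $\tau=\sum_\chi f_\chi^{-1}\tr_{V^\chi}$.

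\begin{theorem}\label{thm:hecke}
We have $K_\cF=\Gr(\cJ_\cF)$, and $\tau$ is a symmetrizing form on this ring. For a suitable function $g$, the representation \eqref{eq:seminormal} is an isomorphism from $\cH$ to $\prod_\cF\cO\otimes_\ZZ K_\cF$.
\end{theorem}

\begin{proof}
Let $\cO K_\cF$ be the $\cO$-span of $K_\cF$, and set $Y_k=\sum_uq^{c_k-m+1}X_ke_u$. Since $X_k^d=1$, the element $(Y_{k+1}-Y_k)e_u$ divides $q^{d(1-m)}(q^{dc_{k+1}}-q^{dc_k})e_u$. It is thus invertible in $e_u\cO K_\cF e_u$ if $c_k\neq c_{k+1}$. We define elements of $\cO K_\cF$ by $T_0=Y_1$ and
\[
T_ke_u=\begin{cases}
\big(-1+\psi_k(1-qX_{k+1}X_k^{-1})\big)e_u&\text{if }c_{k+1}=c_k,\\
(q-1+\psi_k)Y_{k+1}(Y_{k+1}-Y_k)^{-1}e_u&\text{if }c_{k+1}=c_k+1,\\
\big((q-1)Y_{k+1}+\psi_k(Y_{k+1}-qY_k)\big)(Y_{k+1}-Y_k)^{-1}e_u&\text{otherwise.}
\end{cases}
\]
By Proposition \ref{prop:generators}, they act as in \eqref{eq:seminormal}, with
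\[
g(y,y')=\frac{y'(y-qy')}{y(y'-y)}\ \text{ in the first case},\qquad g(y,y')=\frac{qy-y'}{y-y'}\ \text{ in the other two.}
\]
This function satisfies \eqref{eq:g}. We obtain an inclusion $\cH\subseteq\prod_\cF\cO K_\cF$.

It follows that $K_\cF$ spans $\prod_\chi\End_\CC(V^\chi)$ over $\CC$. As $\tau$ is non-degenerate and integral on $K_\cF$, pairing with a $\CC$-basis taken in $K_\cF$ shows that $K_\cF$ is a lattice of rank $\sum_\chi\chi(1)^2$. In particular $\cO K_\cF=\cO\otimes K_\cF$.

By Proposition \ref{prop:tau}, a class in $K_0(\cJ_\cF)$ which vanishes in $K_\cF$ vanishes in $\Gr(\cJ_\cF)$. Conversely, let $a$ vanish in $\Gr(\cJ_\cF)$. By duality, so does $ba$ for every class $b$, hence $\tau(\Tr(b)\Tr(a))=0$. So $\Tr(a)=0$, and $K_\cF=\Gr(\cJ_\cF)$.

The element $z_\cF$ belongs to $\cO[Q]^{W_I}$, so by \eqref{eq:central} it defines a central element of $\cO K_\cF$. By \eqref{eq:schur}, we have $\mathbf{t}(a)=\tau(z_\cF a)\in\cO$ for all $a\in\cO K_\cF$. Let $(h_i)$ and $(h_i^\vee)$ be dual $\cO$-bases of $\cH$ for $\mathbf{t}$. For every $a\in\prod_\cF\cO K_\cF$, we obtain
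\[
a=\sum_i\mathbf{t}(ah_i^\vee)h_i\in\cH.
\]
This proves the isomorphism.

Finally, each factor $1-q^ke^\alpha$ of $z_\cF$ has inverse $(1-q^{dk})^{-1}\sum_{i=0}^{d-1}q^{ik}e^{i\alpha}$ as a function on $\Psi$, and the product of these inverses lies in $\cO[Q]^{W_I}$. So $z_\cF$ is a unit of $\cO K_\cF$, and $\tau$ is a symmetrizing form over $\cO$. Its discriminant on $K_\cF$ is an integer invertible in $\cO\subseteq\ZZ(\!(q)\!)$, hence is $\pm1$.
\end{proof}

Theorem \ref{thm:hecke} is the first part of Theorem \ref{thm:main}, and the second part is contained in Theorem \ref{thm:fourier}. The object of $\cJ_\cF$ underlying $Z_x$ is the right multiplication by $Z_x$ on $\cB_\cF$. Its trace is $\omega_{Z_x}$, so the third part follows from \eqref{eq:tableaux} and Theorem \ref{thm:fourier}.

\end{document}
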